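\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\detc}{\det\nolimits_{\mathbb C}}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,d}
\newcommand{\eps}{\varepsilon}
\title[Ricci curvature of collapsed K\"ahler manifolds]{An \(L^1\) bound for Ricci curvature on closed K\"ahler manifolds without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

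\begin{document}

\begin{abstract}
On a closed K\"ahler manifold with Ricci curvature bounded below, we show that the mean of \(|\Ric|\) is at most a dimensional constant divided by the volume of any one unit ball. Hence the \(L^1\) norm of the Ricci tensor is bounded by the dimension and the diameter, however collapsed the manifold is. The proof uses an elementary inequality, also used by Jiang and Liu, for scalar curvature weighted by a determinant. We prescribe this determinant by a Monge--Amp\`ere equation involving the heat kernel, and control the resulting Ricci contraction by varying the pole of the kernel.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Yau's problem on the integral of the scalar curvature \(S\) \cite[Problem~9]{Yau92} when no lower volume bound is assumed. In the local form stated by Naber \cite[Conjecture~3.5]{Naber}, it asks whether a lower Ricci bound alone controls \(\int_{B_1}S\). We give a positive answer for closed K\"ahler manifolds of bounded diameter, and a positive answer in the mean for all closed K\"ahler manifolds.

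\begin{theorem}\label{thm:main}
Let \((M^n,g,J)\) be a closed connected K\"ahler manifold of real dimension \(n=2m\ge2\) with \(\Ric\ge-(n-1)g\). Then, for every \(p\in M\),
\begin{equation}\label{eq:main}
 \fint_M|\Ric|\dd V\le\frac{C(n)}{\Vol(B_1(p))}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Let \(M\) be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item If \(\diam M\le D\), then \(\int_M|\Ric|\dd V\le C(n,D)\).
\item Whatever the diameter, \(\fint_M\bigl(\int_{B_1(x)}|\Ric|\dd V\bigr)\dd V(x)\le C(n)\).
\item If \(\Ric\ge0\), then for all \(p\in M\) and \(r>0\),
\[
 \Vol(B_r(p))\fint_MS\dd V\le C(n)r^{n-2},\qquad
 \int_MS\dd V\le C(n)(\diam M)^{n-2}.
\]
\end{enumerate}
\end{corollary}

The dependence on the volume in \eqref{eq:main} is optimal. For the product of a round \(\mathbb{CP}^1\) of radius \(\eps\) with a fixed flat torus, both sides have order \(\eps^{-2}\). We do not prove the bound with a dimensional constant on each individual unit ball, either in a closed manifold of large diameter or in a noncompact one. That part of the K\"ahler problem is left open.

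Petrunin \cite{Petrunin} proved the local bound, with no volume assumption, when the sectional curvature is bounded below. Under a Ricci bound it is false for Riemannian manifolds. Hao and Zhu \cite{HaoZhu} and Xu \cite{Xu} found counterexamples to Yau's asymptotic question in dimension three, and Cheng \cite{Cheng} found them in higher dimensions. Xu also disproved the local conjecture, even on compact manifolds. The first inequality in Corollary~\ref{cor:main}(3) has the form of Gromov's volume growth conjecture, for which see Ge \cite{Ge}. There the scalar curvature is bounded below pointwise, whereas here only its mean enters.

In the K\"ahler case, the positive results under a Ricci lower bound that we know of assume noncollapsing. Liu and Sz\'ekelyhidi \cite{LS} treated almost Euclidean balls and noncollapsed polarized manifolds. Jiang and Liu \cite{JL} removed the polarization and proved that \(\int_{B_1(p)}|\Ric|\le C(n,v)\) whenever \(\Vol(B_1(p))\ge v\). On a closed manifold their theorem bounds the mean of \(|\Ric|\) by an unspecified function of the \emph{smallest} volume of a unit ball. Theorem~\ref{thm:main} gives the optimal function, evaluated at the \emph{largest} such volume.

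One step of our proof has a counterpart in \cite{JL}. Jiang and Liu multiply the scalar curvature by a Gram determinant, which is the squared norm of a section of the canonical bundle. Linear algebra bounds the product by a Ricci contraction \cite[Lemma~3.2]{JL}. The remainder, which comes from the failure of the determinant to equal one, is estimated linearly in an entropy drop and summed over necks. Their section is built from splitting functions and a cone function. A collapsed ball does not carry enough such functions, and the neck decomposition is not available.

We use the same linear algebra with a different weight. For each point \(x\) and small time \(t\), we use Yau's theorem to produce a K\"ahler metric whose determinant is prescribed by the heat kernel \(H_t(x,\cdot)\). The weight is then bounded below near \(x\), so there is no remainder. The Ricci contraction is no longer controlled by a Bochner formula for harmonic functions. Proposition~\ref{prop:key} controls it instead by the Laplacian in \(x\) of the energy of the new metric and by the drop of this energy across scales. The drops telescope, and Proposition~\ref{prop:growth} bounds their mean by a dimensional constant. The proof of the latter proposition also gives a uniform form of Tian's exponential estimate \cite{Tian}.

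\begin{theorem}\label{thm:alpha}
Let \(M\) be as in Theorem~\ref{thm:main}, with K\"ahler form \(\omega\) and \(\diam M\le D\). There are \(\alpha,C>0\), depending only on \(n\) and \(D\), such that
\[
 \fint_Me^{\alpha(\max\psi-\psi)}\dd V\le C
\]
for every smooth \(\psi\) with \(\omega+i\partial\bar\partial\psi\ge0\).
\end{theorem}

Several other ideas are borrowed. Concentrating Monge--Amp\`ere mass at a point by Yau's theorem is due to Demailly \cite{Demailly}. Gigli and Mantegazza \cite{GM} observed that the cost of transporting heat kernels detects the Ricci tensor to first order in time. The subharmonicity of the logarithm of the volume form along geodesics of K\"ahler potentials goes back to Bedford and Burns \cite{BB} and underlies the convexity of the K-energy \cite{BeBe,CLP}. The invariance of the distribution of the velocity of a geodesic is due to Berndtsson \cite{Berndtsson}. For projective manifolds, the theorem of Miyaoka and Mori \cite{MM} bounds the mean scalar curvature by a multiple of the reciprocal of a Seshadri constant. Proposition~\ref{prop:key} plays a similar role here, but we use no algebraic geometry.

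Section~\ref{sec:background} collects the known results that we need and defines the family of metrics. Section~\ref{sec:key} proves the pointwise estimate for the scalar curvature, and Section~\ref{sec:growth} proves the bound for the energy. Section~\ref{sec:proof} averages over scales and finishes the proofs.

\section{K\"ahler potentials and heat kernels}\label{sec:background}

Throughout, \(M\) is as in Theorem~\ref{thm:main}. We write
\[
 \kappa=n-1,\qquad V=\Vol(M),
\]
so that \(\Ric+\kappa g\ge0\) and \(S+n\kappa\ge0\). The operator \(\Delta\) is the Riemannian Laplacian, and traces of endomorphisms are real traces. Positive constants \(c,C\) depend only on \(n\), unless other arguments are shown. A constant \(C_M\) may depend on \((M,g,p)\), but not on the parameters \(x,t,L\) used below. All constants \(C_M\) disappear in the final limit.

\subsection{Potentials and their energy}

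A \emph{potential} is a smooth real function \(\phi\) with \(\omega_\phi=\omega+i\partial\bar\partial\phi>0\). Its metric is \(g_\phi=g(A_\phi\cdot,\cdot)\), and the subscript \(\phi\) marks the corresponding norms, Laplacian and volume. The endomorphism \(A_\phi\) is positive and commutes with \(J\). We have
\begin{equation}\label{eq:trace}
 \tr A_\phi=n+\Delta\phi,\qquad dV_\phi=\detc A_\phi\dd V,
\end{equation}
and, along a smooth path of potentials,
\begin{equation}\label{eq:variation}
 \partial_s(dV_\phi)=\tfrac12\Delta_\phi\dot\phi\dd V_\phi.
\end{equation}

The functional below is Aubin's \(I-J\), up to normalization. Viewed as a function of the measure \(dV_\phi\), it is the pluricomplex energy of \cite{BBGZ}.

\begin{definition}
For a potential \(\phi\), set
\[
 E(\phi)=\int_0^1\!\int_M\phi\dd V_{s\phi}\dd s,\qquad
 \E(\phi)=E(\phi)-\int_M\phi\dd V_\phi.
\]
\end{definition}

By \eqref{eq:variation}, \(\int\phi\dd V_{s\phi}\) is nonincreasing in \(s\). Therefore
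\begin{equation}\label{eq:energy-bounds}
 0\le\E(\phi)\le\int_M\phi\,(dV-dV_\phi).
\end{equation}
Along any smooth path, \(\frac d{ds}E(\phi)=\int\dot\phi\dd V_\phi\); see \cite{BBGZ}. Writing \(dV_\phi=F\dd V\), we obtain
\begin{equation}\label{eq:first-variation}
 \frac d{ds}\E(\phi)=-\int_M\phi\,\dot F\dd V.
\end{equation}

We use two existence theorems, and none of the estimates from their proofs.

\begin{theorem}[\cite{Yau78}]\label{thm:yau}
If \(F>0\) is smooth and \(\int F\dd V=V\), there is a unique potential \(\phi\) with \(dV_\phi=F\dd V\) and \(\int\phi\dd V=0\).
\end{theorem}

By the implicit function theorem, \(\phi\) depends smoothly on parameters when \(F\) does.

\begin{theorem}[\cite{Chen}]\label{thm:chen}
Let \(\phi\) be a potential. For all sufficiently small \(\eps>0\), there is a smooth function \(u\) on \([0,1]\times M\) such that each \(u_s\) is a potential, \(u_0=0\), \(u_1=\phi\), and
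\begin{equation}\label{eq:geodesic}
 \bigl(\ddot u-\tfrac12|d\dot u|_u^2\bigr)\dd V_u=\eps\dd V.
\end{equation}
\end{theorem}

\subsection{Heat kernels}

Let \(P_t=e^{t\Delta}\), with kernel \(H_t(x,y)\). The following mean value inequality does not require a lower volume bound.

\begin{lemma}\label{lem:mean}
Let \(w\ge0\) be smooth with \(\Delta w\le2\kappa w+b\), where \(b\ge0\) is constant. Then, for \(q\in M\) and \(r>0\),
\[
 \fint_{B_r(q)}w\dd V\le C(n,r)\bigl(w(q)+b\bigr).
\]
\end{lemma}

\begin{proof}
We have \(\partial_tP_tw\le2\kappa P_tw+b\), so \(P_{r^2}w(q)\le C(n,r)(w(q)+b)\). By the Li--Yau estimates \cite{LY}, \(H_{r^2}(q,\cdot)\ge c(n,r)/\Vol(B_r(q))\) on \(B_r(q)\).
\end{proof}

The short-time expansion of the heat kernel \cite[Chapter~2]{BGV} gives \(t_0\in(0,e^{-1})\), depending on \(M\), such that for \(t\le t_0\)
\begin{gather}
 H_t\le C_Mt^{-m},\qquad H_t(x,y)<V^{-1}\quad\text{if }d(x,y)\ge1,\label{eq:heat-upper}\\
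 t^mH_t(x,\cdot)\ge c\quad\text{on }B_{\sqrt t}(x),\qquad
 \int_{B_{\sqrt t}(x)}H_t(x,\cdot)\dd V\ge c.\label{eq:heat-lower}
\end{gather}
We will decrease \(t_0\) finitely many times. The next lemma describes how the kernel moves with its pole.

\begin{lemma}\label{lem:transport}
There are linear maps \(\Pi=\Pi_t(x,y):T_xM\to T_yM\), smooth in \((x,y,t)\), with the following properties.
\begin{enumerate}
\item For smooth \(f\) and \(e\in T_xM\),
\[
 d(P_tf)_x(e)=\int_Mdf(\Pi e)\,H_t(x,\cdot)\dd V.
\]
\item \(\Pi J=J\Pi\) and \(\Pi\Pi^*\le e^{2\kappa t}\Id\).
\item If \(t\le t_0\) and \(d(x,y)\le\sqrt t\), then
\[
 |\Pi-\mathcal P(\Id-t\Ric_x)|\le C_Mt^{3/2},
\]
where \(\mathcal P\) is parallel transport along the minimizing geodesic from \(x\) to \(y\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\vec P_t\) be the heat semigroup of the Hodge Laplacian on one-forms. Since \(H_t>0\), we may define \(\Pi\) by writing its kernel in the form
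\[
 (\vec P_t\beta)_x(e)=\int_M\beta(\Pi e)H_t(x,\cdot)\dd V.
\]
Then (1) is the identity \(dP_t=\vec P_td\). The Hodge Laplacian is \(\nabla^*\nabla+\Ric\), which commutes with \(J\). It satisfies the domination inequality \(|\vec P_t\beta|\le e^{\kappa t}P_t|\beta|\) \cite{HSU}. These two facts give (2).

Near the diagonal, each of the two heat kernels equals
\[
 (4\pi t)^{-m}e^{-d^2/4t}\bigl(\Phi_0+t\Phi_1+O(t^2)\bigr)
\]
with smooth coefficients \cite{BGV,Gilkey}. The coefficient \(\Phi_0\) for one-forms is the scalar one multiplied by parallel transport, and the scalar one equals \(1\) on the diagonal. On the diagonal, \(\Phi_1\) is \(S/6\) for functions and \(S/6-\Ric\) for one-forms. Dividing one expansion by the other gives (3), with an error \(O(td+t^2)\).
\end{proof}

\subsection{The family of potentials}

We now fix the objects used in the rest of the proof. The mass to be concentrated is
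\[
 a=\tfrac14\Vol(B_1(p))\le\tfrac14V.
\]

\begin{definition}
For \(x\in M\) and \(t>0\), let \(\phi_{x,t}\) be the potential given by Theorem~\ref{thm:yau} with
\begin{equation}\label{eq:family}
 \detc A_{\phi_{x,t}}=F_{x,t}:=1-\frac aV+aH_t(x,\cdot).
\end{equation}
Put
\[
 W(x,t)=\frac1a\E(\phi_{x,t}),\qquad
 \Theta(x,t)=t\int_M\tr A_{\phi_{x,t}}\,H_t(x,\cdot)\dd V>0.
\]
\end{definition}

By \eqref{eq:first-variation}, the heat equation and \eqref{eq:trace},
\begin{equation}\label{eq:drop}
 \partial_tW=-\int_M\Delta\phi_{x,t}\,H_t(x,\cdot)\dd V=n-\frac{\Theta}{t}.
\end{equation}
Thus \(\Theta\) is, up to the term \(nt\), the drop of \(W\) per unit of \(\log t\).

\section{A scalar curvature estimate in terms of the energy}\label{sec:key}

The goal of this section is the following pointwise inequality. The Laplacian acts in the variable \(x\).

\begin{proposition}\label{prop:key}
After decreasing \(t_0\), we have, on \(M\times(0,t_0]\),
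\begin{equation}\label{eq:key}
 c\,a\,(S+n\kappa)\,\Theta^{1-m}\le n+2n\Theta-\Delta W.
\end{equation}
\end{proposition}

\noindent\textit{Idea of the proof.}
Fix \((x,t)\) and write \(\phi=\phi_{x,t}\), \(A=A_\phi\), \(F=F_{x,t}\) and \(H=H_t(x,\cdot)\). We keep these abbreviations throughout the section. As in \cite{JL}, the product \((S+n\kappa)\detc(tA)\) is bounded by the contraction of \(\Ric+\kappa g\) with \(tA\), multiplied by a power of \(\tr(tA)\). Near \(x\), equation \eqref{eq:family} gives \(\detc(tA)\ge ca\). This accounts for the left side of \eqref{eq:key}.

To bound the contraction, we differentiate \(W\) twice in \(x\). The result is the sum of \(\partial_tW\), which is close to \(-\Theta/t\), and the cost of moving the measure \(H\dd V\). The complex structure allows us to bound this cost by \(\int\tr(A\Pi\Pi^*)H\), with constant exactly one. Since \(\Pi\Pi^*\) is close to \(\Id-2t\Ric\), the terms of order \(1/t\) cancel. The Ricci contraction is what remains.

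\subsection{The weighted term}

The first lemma is the determinant inequality in the proof of \cite[Lemma~3.2]{JL}, with its dependence on the trace made explicit.

\begin{lemma}\label{lem:det}
Let \(G\) and \(R\) be symmetric endomorphisms of \(T_yM\), with \(G>0\), \(GJ=JG\) and \(R\ge0\). Then
\[
 \detc G\cdot\tr R\le(\tr G)^{m-1}\tr(GR).
\]
\end{lemma}

\begin{proof}
Let \(\lambda_1\le\dots\le\lambda_m\) be the eigenvalues of \(G\) as a complex linear map. Then \(\detc G\le\lambda_1(\tr G)^{m-1}\) and \(\lambda_1\tr R\le\tr(GR)\).
\end{proof}

We apply this inequality on the ball where the heat kernel is large. On \(B=B_{\sqrt t}(x)\), put
\[
 R=\mathcal P(\Ric_x+\kappa\Id)\mathcal P^{-1}\ge0.
\]

\begin{lemma}\label{lem:weighted}
For \(t\le t_0\),
\[
 t\int_B\tr(AR)\,H\dd V\ge c\,a\,(S(x)+n\kappa)\,\Theta^{1-m}.
\]
\end{lemma}

\begin{proof}
On \(B\) we have \(\detc(tA)=t^mF\ge at^mH\ge ca\), by \eqref{eq:heat-lower}. Lemma~\ref{lem:det} with \(G=tA\) gives
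\[
 t\tr(AR)\ge c\,a\,(S(x)+n\kappa)(t\tr A)^{1-m}.
\]
Let \(h=\int_BH\dd V\ge c\). The function \(z\mapsto z^{1-m}\) is convex and nonincreasing on \((0,\infty)\). By Jensen's inequality,
\[
 \int_B(t\tr A)^{1-m}H\dd V\ge h(\Theta/h)^{1-m}=h^m\Theta^{1-m}.\qedhere
\]
\end{proof}

\subsection{The second variation}

The next lemma takes the place of the Bochner formulas in \cite{JL}.

\begin{lemma}\label{lem:second}
For all \(x\in M\) and \(t>0\),
\[
 \Delta W\le n-\int_M\tr\bigl(A(\Id-\Pi\Pi^*)\bigr)H\dd V.
\]
\end{lemma}

\begin{proof}
Move \(x\) along the geodesic with initial velocity \(e\in T_xM\). Dots denote derivatives at the initial point, and we put \(\eta_e=\dot\phi\). Differentiating \eqref{eq:first-variation} gives
\[
 a\ddot W=-\int_M\phi\,\ddot F\dd V+Q(e),\qquad
 Q(e):=-\int_M\eta_e\dot F\dd V.
\]
Sum over an orthonormal basis \(e_1,Je_1,\dots,e_m,Je_m\). The terms \(\ddot F\) add up to \(a\Delta_xH=\partial_tF\), so
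\begin{equation}\label{eq:laplacian}
 a\Delta W=a\,\partial_tW+\sum_{j=1}^m\bigl(Q(e_j)+Q(Je_j)\bigr).
\end{equation}
There are two expressions for \(Q(e)\). The first follows from \eqref{eq:variation}, and the second from Lemma~\ref{lem:transport}(1) applied to the fixed function \(\eta_e\):
\begin{equation}\label{eq:Q}
 Q(e)=\frac12\int_M|d\eta_e|_\phi^2\dd V_\phi
     =-a\int_Md\eta_e(\Pi e)\,H\dd V.
\end{equation}

We treat \(e\) and \(Je\) together. Set
\[
 Q=Q(e)+Q(Je),\qquad \beta=d\eta_e+d\eta_{Je}\circ J.
\]
The cross term in \(\int|\beta|_\phi^2\dd V_\phi\) is a constant multiple of
\(\int d\eta_e\wedge d\eta_{Je}\wedge\omega_\phi^{m-1}\), which vanishes by Stokes' theorem. Since \(\Pi J=J\Pi\), we conclude from \eqref{eq:Q} that
\[
 \int_M|\beta|_\phi^2\dd V_\phi=2Q,\qquad
 Q=-a\int_M\beta(\Pi e)\,H\dd V.
\]
Moreover \(aH\dd V\le dV_\phi\), by \eqref{eq:family}. The Cauchy--Schwarz inequality now gives
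\[
 Q\le(2Q)^{1/2}\Bigl(a\int_Mg_\phi(\Pi e,\Pi e)H\dd V\Bigr)^{1/2}.
\]
As \(g_\phi\) is \(J\)-invariant, it follows that
\[
 Q(e)+Q(Je)\le a\int_M\bigl(g_\phi(\Pi e,\Pi e)+g_\phi(\Pi Je,\Pi Je)\bigr)H\dd V.
\]
The sum in \eqref{eq:laplacian} is therefore at most \(a\int\tr(A\Pi\Pi^*)H\dd V\). Substituting \eqref{eq:drop} finishes the proof.
\end{proof}

\subsection{Completion of the pointwise estimate}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put \(N=e^{2\kappa t}\Id-\Pi\Pi^*\). Lemma~\ref{lem:second} can be written as
\[
 \int_M\tr(AN)H\dd V\le n+\frac{e^{2\kappa t}-1}{t}\,\Theta-\Delta W.
\]
By Lemma~\ref{lem:transport}(2), \(N\ge0\) everywhere, so we may restrict the integral to \(B\). On \(B\), Lemma~\ref{lem:transport}(3) gives \(N\ge2tR-C_Mt^{3/2}\Id\). Hence
\[
 2t\int_B\tr(AR)H\dd V
 \le n+\Bigl(\frac{e^{2\kappa t}-1}{t}+C_Mt^{1/2}\Bigr)\Theta-\Delta W.
\]
The coefficient of \(\Theta\) tends to \(2\kappa<2n\) as \(t\to0\). Decrease \(t_0\) accordingly and apply Lemma~\ref{lem:weighted}.
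\end{proof}

\section{Growth of the energy}\label{sec:growth}

To use Proposition~\ref{prop:key}, we need an upper bound for the mean of \(\Theta\) over many scales. By \eqref{eq:drop}, this amounts to a logarithmic bound for \(W\). It is essential that the leading coefficient at \(p\) is dimensional.

\begin{proposition}\label{prop:growth}
There is \(C_1=C_1(n)>0\) such that, for \(t\le t_0\) and \(x\in M\),
\[
 0\le W(x,t)\le C_M\log\frac1t,\qquad
 W(p,t)\le C_1\log\frac1t+C_M.
\]
\end{proposition}

We will join \(0\) to \(\phi_{x,t}\) by the approximate geodesic of Theorem~\ref{thm:chen}. Its initial velocity satisfies a Laplacian inequality for the original metric, to which Lemma~\ref{lem:mean} applies.

\subsection{A Laplacian bound for the initial velocity}

\begin{lemma}\label{lem:velocity}
Let \(\phi\) be a potential with \(\min\phi=0\) and \(dV_\phi\le e^b\dd V\), where \(b\ge1\). Let \(u\) be given by Theorem~\ref{thm:chen}, and put \(f=\dot u_0\). If \(\eps\) is sufficiently small, then
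\[
 -\eps\le f\le\phi\le\dot u_1,\qquad
 \tfrac12\Delta f\le\kappa f+b+\sqrt\eps.
\]
\end{lemma}

\begin{proof}
Write \(\ell=\log(dV_u/dV)\) and
\[
 \gamma=\ddot u-\tfrac12|d\dot u|_u^2=\eps e^{-\ell}>0.
\]
In particular \(u\) is convex in \(s\), which gives \(f\le\phi\le\dot u_1\).

Regard \(u\) as a function on \(M\times\{0\le\operatorname{Re}\tau\le1\}\), with \(s=\operatorname{Re}\tau\), and let \(\Omega=\omega+i\partial\bar\partial u\). In local coordinates write \(\omega=ig_{j\bar k}\,dz^j\wedge d\bar z^k\). The restriction of \(\Omega\) to each slice is \(\omega_u>0\), and the Schur complement of this block is \(\gamma/4\). Thus \(\Omega\) is a K\"ahler form, and \eqref{eq:geodesic} gives
\begin{equation}\label{eq:Omega}
 \det\Omega=\frac\eps4\det(g_{j\bar k}),\qquad
 \Omega^{\tau\bar\tau}=\frac4\gamma.
\end{equation}
All functions below are independent of \(\operatorname{Im}\tau\), so they attain their extrema.

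At an interior minimum of \(u+\eps s(1-s)\) we would have
\(\Omega\ge\omega+\frac\eps2\,i\,d\tau\wedge d\bar\tau\). This contradicts the first identity in \eqref{eq:Omega}. Since the boundary values are nonnegative,
\begin{equation}\label{eq:barrier}
 u\ge-\eps s(1-s).
\end{equation}
Differentiating at \(s=0\) gives \(f\ge-\eps\).

By \eqref{eq:Omega}, the Ricci form of \(\Omega\) is the pullback of the Ricci form of \(\omega\). It is therefore at least \(-\kappa\omega\). The second identity in \eqref{eq:Omega} shows that \(\ell\) differs from \(\log|d\tau|_\Omega^2\) by a constant. Let \(\Box=\tr_\Omega i\partial\bar\partial\) be the complex Laplacian, and let \(\xi\) be the \((1,0)\)-vector corresponding to \(d\tau\) under \(\Omega\). The Bochner formula for the nonvanishing holomorphic form \(d\tau\), together with the Cauchy--Schwarz inequality, gives
\[
 \Box\ell=\Box\log|d\tau|_\Omega^2
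 \ge\frac{\Ric_\Omega(\xi,\bar\xi)}{|\xi|_\Omega^2}
 \ge-\kappa\tr_\Omega\omega.
\]
We also have
\[
 \Box u=m+1-\tr_\Omega\omega,\qquad \Box s=0,\qquad \Box s^2=2/\gamma.
\]
Consequently the function
\[
 Z=\ell-\kappa u-bs-\sqrt\eps\,s(1-s)
\]
satisfies \(\Box Z\ge-\kappa(m+1)+2\sqrt\eps/\gamma\). At an interior maximum of \(Z\), it follows that
\[
 e^\ell=\eps/\gamma\le\tfrac12\kappa(m+1)\sqrt\eps.
\]
By \eqref{eq:barrier}, \(Z<0\) at such a point when \(\eps\) is small. On the boundary, \(Z=0\) at \(s=0\) and \(Z\le0\) at \(s=1\). Hence \(Z\le0\) everywhere, and \(\partial_sZ\le0\) at \(s=0\). By \eqref{eq:variation}, \(\partial_s\ell=\frac12\Delta f\) there. This is the required inequality.
\end{proof}

\subsection{Sublevel sets and oscillation}

The next lemma carries the mean value inequality from one end of the geodesic to the other.

\begin{lemma}\label{lem:sublevel}
Let \(\phi\) be a potential with \(dV_\phi\le e^b\dd V\), where \(b\ge1\), and let \(q\) be a minimum point of \(\phi\). Then, for every \(r>0\),
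\[
 \Vol_\phi\bigl\{\phi\le\phi(q)+C(n,r)b\bigr\}\ge\tfrac12\Vol(B_r(q)).
\]
\end{lemma}

\begin{proof}
We may assume \(\phi(q)=0\). In the notation of Lemma~\ref{lem:velocity}, with \(\eps\le1\), the function \(w=f+\eps\) satisfies
\[
 w\ge0,\qquad w(q)\le\eps,\qquad \Delta w\le2\kappa w+4b.
\]
By Lemma~\ref{lem:mean} and Chebyshev's inequality, there is \(\Lambda=C(n,r)b\), independent of \(\eps\), such that
\[
 \Vol\{f\le\Lambda\}\ge\tfrac12\Vol(B_r(q)).
\]
Choose a smooth function \(\chi:\mathbb R\to[0,1]\) that equals \(1\) on \((-\infty,\Lambda]\), vanishes on \([2\Lambda,\infty)\), and has \(|\chi'|\le2/\Lambda\). By \eqref{eq:variation}, integration by parts and \eqref{eq:geodesic},
\[
 \frac d{ds}\int_M\chi(\dot u)\dd V_u
 =\int_M\chi'(\dot u)\bigl(\ddot u-\tfrac12|d\dot u|_u^2\bigr)\dd V_u
 =\eps\int_M\chi'(\dot u)\dd V.
\]
Since \(\phi\le\dot u_1\), we obtain
\[
 \Vol_\phi\{\phi\le2\Lambda\}\ge\int_M\chi(\dot u_1)\dd V_\phi
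 \ge\int_M\chi(f)\dd V-\frac{2\eps V}{\Lambda}
 \ge\tfrac12\Vol(B_r(q))-\frac{2\eps V}{\Lambda}.
\]
Let \(\eps\to0\).
\end{proof}

If only a small mass has been concentrated, this sublevel set must also be large for the original volume. That bounds the oscillation of the potential.

\begin{lemma}\label{lem:osc}
Let \(\diam M\le D\) and \(0<\mu\le V/4\). Let \(\rho\ge0\) be smooth with \(\int\rho\dd V=1\), and let \(\phi\) be a potential with
\[
 dV_\phi=\Bigl(1-\frac\mu V+\mu\rho\Bigr)dV\le e^b\dd V,\qquad b\ge1.
\]
If \(q\) is a minimum point of \(\phi\) and \(\Vol(B_r(q))\ge4\mu\), then
\[
 \osc\phi\le C(n,r)b+C(n,D)\frac V\mu.
\]
\end{lemma}

\begin{proof}
Let \(\Sigma\) be the sublevel set in Lemma~\ref{lem:sublevel}. Then
\[
 2\mu\le\Vol_\phi(\Sigma)\le\Vol(\Sigma)+\mu,
\]
so \(\Vol(\Sigma)\ge\mu\). By \eqref{eq:trace}, \(\Delta(\max\phi-\phi)\le n\). Lemma~\ref{lem:mean}, applied at a maximum point of \(\phi\) with radius \(D+1\), gives
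\begin{equation}\label{eq:L1}
 \int_M(\max\phi-\phi)\dd V\le C(n,D)V.
\end{equation}
Thus \(\max\phi-\phi\le C(n,D)V/\mu\) at some point of \(\Sigma\). At the same point, \(\phi-\min\phi\le C(n,r)b\).
\end{proof}

\subsection{Completion of the energy bound}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Write \(\phi=\phi_{x,t}\). By \eqref{eq:energy-bounds} and \eqref{eq:family},
\[
 0\le W(x,t)\le\fint_M\phi\dd V-\int_M\phi\,H_t(x,\cdot)\dd V\le\osc\phi.
\]
We apply Lemma~\ref{lem:osc} with \(\mu=a\) and \(\rho=H_t(x,\cdot)\). By \eqref{eq:heat-upper}, we may take \(b=m\log(1/t)+C_M\). The radius \(r=\diam M+1\) is admissible for every \(x\), because \(4a\le V\). This proves the first bound.

Now let \(x=p\). At a minimum point \(q\) of \(\phi\) we have \(\omega_\phi\ge\omega\), hence \(F_{p,t}(q)\ge1\) and \(H_t(p,q)\ge V^{-1}\). By \eqref{eq:heat-upper}, \(d(p,q)<1\). Therefore
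\[
 \Vol(B_2(q))\ge\Vol(B_1(p))=4a,
\]
and the radius \(r=2\) is admissible. This proves the second bound.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to average \eqref{eq:key} over a long range of scales. The same inequality will transfer the energy bound from the point \(p\) to the rest of the manifold.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For \(x\in M\) and \(s\ge0\), put
\[
 \Gamma(x,s)=\int_0^s\Theta(x,t_0e^{-s'})\dd s'.
\]
This function is nonnegative and nondecreasing in \(s\). By \eqref{eq:drop}, the drops telescope:
\begin{equation}\label{eq:telescope}
 |\Gamma(x,s)-W(x,t_0e^{-s})|\le C_M.
\end{equation}
For \(L\ge1\), define
\[
 \sigma_L(x)=\frac{\Gamma(x,L)}L,\qquad
 U_L(x)=\frac1L\int_0^LW(x,t_0e^{-s})\dd s.
\]
Average \eqref{eq:key} over \(t=t_0e^{-s}\), \(0\le s\le L\). Jensen's inequality for \(z\mapsto z^{1-m}\) gives
\begin{equation}\label{eq:averaged}
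 c\,a\,(S+n\kappa)\,\sigma_L^{1-m}\le n+2n\sigma_L-\Delta U_L.
\end{equation}

We claim that
\begin{equation}\label{eq:slope}
 \int_M(\sigma_L-2C_1)_+\dd V\le\frac{C_M}L.
\end{equation}
By \eqref{eq:telescope} and the first bound in Proposition~\ref{prop:growth}, \(\sigma_L\le C_M\). The left side of \eqref{eq:averaged} is nonnegative, so \(\Delta U_L\le C_M\). Lemma~\ref{lem:mean}, applied at a minimum point of \(U_L\) with radius \(\diam M+1\), gives
\begin{equation}\label{eq:U}
 \int_M(U_L-\min U_L)\dd V\le C_M\qquad\text{for all }L\ge1.
\end{equation}
The second bound in Proposition~\ref{prop:growth} gives
\[
 \min U_{2L}\le U_{2L}(p)\le C_1L+C_M.
\]
On the other hand, \eqref{eq:telescope} and the monotonicity of \(\Gamma\) give
\(U_{2L}\ge\frac12\Gamma(\cdot,L)-C_M\). Combining the last two inequalities,
\[
 \sigma_L\le2C_1+\frac2L\bigl(U_{2L}-\min U_{2L}+C_M\bigr).
\]
Together with \eqref{eq:U}, this proves \eqref{eq:slope}.

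Let \(M_L=\{\sigma_L\le3C_1\}\). Integrate \eqref{eq:averaged} over \(M\). The Laplacian term vanishes, and \eqref{eq:slope} yields
\[
 c\,a\,(3C_1)^{1-m}\int_{M_L}(S+n\kappa)\dd V
 \le(n+4nC_1)V+\frac{C_M}L.
\]
By \eqref{eq:slope} again, \(\Vol(M\setminus M_L)\to0\) as \(L\to\infty\). Since \(S\) is a fixed continuous function, we may pass to the limit:
\[
 \fint_M(S+n\kappa)\dd V\le\frac{C(n)}a.
\]
Finally, \(|\Ric|\le(S+n\kappa)+\sqrt n\,\kappa\), and \(a\le C(n)\) by volume comparison. As \(4a=\Vol(B_1(p))\), this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If \(\diam M\le D\), the Bishop--Gromov inequality gives \(V\le C(n,D)\Vol(B_1(p))\), which proves (1). By Fubini's theorem, the left side of (2) equals
\[
 \fint_M|\Ric|(y)\Vol(B_1(y))\dd V(y).
\]
This is at most \(C(n)\), by \eqref{eq:main} with \(p\) chosen to maximize \(\Vol(B_1(p))\). For (3), apply \eqref{eq:main} to the metric \(r^{-2}g\), and then take \(r=2\diam M\).
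\end{proof}

The exponential estimate follows by applying Lemma~\ref{lem:osc} to a measure concentrated on a sublevel set.

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
In this proof, constants depend on \(n\) and \(D\). Normalize \(\max\psi=0\). The proof of \eqref{eq:L1} applies to \(\psi\) and gives \(\int|\psi|\dd V\le CV\).

Suppose that \(\Sigma=\{\psi<-\lambda\}\) is nonempty, where \(\lambda>0\). Choose a smooth \(\rho\), supported in \(\Sigma\), with \(\int\rho\dd V=1\) and \(0\le\rho\le2/\Vol(\Sigma)\). By Theorem~\ref{thm:yau}, there is a potential \(\phi\) with
\[
 dV_\phi=\bigl(\tfrac34+\tfrac V4\rho\bigr)\dd V,\qquad \min\phi=0.
\]
Lemma~\ref{lem:osc} applies with \(\mu=V/4\), \(r=D+1\) and \(b=1+\log(V/\Vol(\Sigma))\). It gives \(\max\phi\le Cb\).

For \(0\le j<m\), let \(T_j=\omega_\phi^j\wedge\omega^{m-1-j}\). Integration by parts and \(-i\partial\bar\partial\psi\le\omega\) give
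\[
 \int_M(-\psi)(\omega_\phi-\omega)\wedge T_j
 =\int_M\phi\,(-i\partial\bar\partial\psi)\wedge T_j
 \le\max\phi\int_M\omega^m.
\]
Summing over \(j\), we obtain
\[
 \frac{\lambda V}4\le\int_M(-\psi)\dd V_\phi
 \le\int_M(-\psi)\dd V+mV\max\phi\le CVb.
\]
Hence \(\Vol\{\psi<-\lambda\}\le eVe^{-\lambda/C}\) for all \(\lambda>0\). The theorem follows with \(\alpha=1/(2C)\).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BB} E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in \(\mathbb C^n\) and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa \textbf{6} (1979), 381--414.
\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{BeBe} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017), 1165--1196.
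\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES \textbf{117} (2013), 179--245.
\bibitem{Berndtsson} B. Berndtsson, \emph{Probability measures related to geodesics in the space of K\"ahler metrics}, arXiv:0907.1806.
\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.
\bibitem{CLP} X. X. Chen, L. Li and M. P\u aun, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse Math. \textbf{25} (2016), 935--957.
\bibitem{Cheng} H. Cheng, \emph{Unbounded normalized scalar curvature integrals in dimension four}, arXiv:2609.10323.
\bibitem{Demailly} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993), 323--374.
\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
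\bibitem{GM} N. Gigli and C. Mantegazza, \emph{A flow tangent to the Ricci flow via heat kernels and mass transport}, Adv. Math. \textbf{250} (2014), 74--104.
\bibitem{Gilkey} P. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.
\bibitem{HaoZhu} T. Hao and J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem{HSU} H. Hess, R. Schrader and D. Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. \textbf{15} (1980), 27--37.
\bibitem{JL} W. Jiang and G. Liu, \emph{An \(L^1\) bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.
\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.
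\bibitem{LS} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. \textbf{32} (2022), 236--279.
\bibitem{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.
\bibitem{Naber} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA \textbf{16} (2020), Paper 104.
\bibitem{Petrunin} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. \textbf{20} (2009), 255--265.
\bibitem{Tian} G. Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler manifolds with \(C_1(M)>0\)}, Invent. Math. \textbf{89} (1987), 225--246.
\bibitem{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\bibitem{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.
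\bibitem{Yau92} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a great geometer of the twentieth century, International Press, 1992, 275--319.
\end{thebibliography}
\end{document}
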